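\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{ques}[theo]{Questions}
\newtheorem{rema}[theo]{Remark}

\def\P{{\bf P}}
\def\A{{\bf A}}
\def\Z{{\bf Z}}
\def\F{{\bf F}}
\def\G{{\bf G}}
\def\calo{{\mathcal O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\dv}{div}

\title[The Grunwald--Wang defect and zero-cycles]{The Grunwald--Wang defect and a Mordell--Weil theorem for zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\sc Abstract.} For a finite commutative group and a number field $k$, the defect in the Grunwald--Wang problem over $k(t)$ at finitely many rational points is finite. We prove an additive form of this statement for every finite group $G$: the $G$-extensions of $k$ fall into finitely many classes under rational equivalence. This comes from a Mordell--Weil theorem for smooth projective varieties whose zero-cycles are supported on a curve over fields of cohomological dimension one. On such a variety the points of bounded degree span a finitely generated subgroup of $\CH_0$, and the whole of $\CH_0$ is finitely generated if the variety has regular models. The theorem applies in all dimensions to quotients of linear algebraic groups by arbitrary subgroups, to conic and quadric bundles, and to cubic hypersurfaces containing a line.}

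\section{Introduction}

Let $k$ be a field of characteristic zero, $G$ a finite \'etale $k$-group scheme and $T$ a finite set of rational points of $\P^1_k$. Put $K=k(t)$. The generalized Grunwald--Wang problem concerns the image of
$$
H^1(K,G)\to\prod_{v\in T}H^1(K_v,G).
$$
For commutative $G$, Harari and Szamuely \cite{hs} identify the cokernel with the quotient of $H^1(k,S)^T$ by the diagonal, where $S$ is a flasque torus attached to $G$. They show that it may be infinite, but that it is finite when $k$ is finitely generated.

For general $G$ the torus is replaced by geometry. Embed $G$ in ${\rm SL}_N$ and let $X$ be a smooth compactification of ${\rm SL}_N/G$. A $G$-torsor over $k$ determines a point of $X(k)$ up to $R$-equivalence, hence a class in the Chow group $\CH_0(X)$. Two fibres of a $G$-cover of $\P^1_k$ at rational points give $R$-equivalent points. When $G$ is commutative, the surjection $H^1(k,G)\to H^1(k,S)$ factors through $\CH_0(X)$, because $S$-torsors extend to $X$ \cite{ctsja}. Writing $A_0(X)\subset\CH_0(X)$ for the subgroup of degree zero, we are led to the following questions.

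\begin{ques}\label{ques}
Let $k$ be a number field.
\begin{enumerate}
\item Is the image of $H^1(k,G)$ in $\CH_0(X)$ finite?
\item Is the group $A_0(X)$ finite?
\end{enumerate}
\end{ques}

These are cases of well-known questions on rationally connected varieties. Question (1) is the additive form of the finiteness problem for $R$-equivalence (\cite{witsurvey}, Section 2.4). Finiteness of $A_0$ over number fields is known for geometrically rational surfaces (Bloch \cite{bloch}, Colliot-Th\'el\`ene \cite{ct83}) and for certain quadric fibrations over curves \cite{ps}. For homogeneous spaces the theorems of Harpaz--Wittenberg \cite{hw20} and Demeio \cite{demeio} produce global cycles and points with prescribed local behaviour, but they do not produce equivalences between them.

We answer the first question, and we answer the second one whenever the singularities of an integral model can be resolved. Say that a smooth projective $k$-variety $X$ {\em has regular models} if for every finite place $v$ it extends to a regular projective flat scheme over the ring of integers of $k_v$. This is automatic at places of good reduction.

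\begin{theo}\label{homog}
Let $k$ be a number field, $\mathcal G$ a connected linear algebraic $k$-group, $H$ any closed subgroup and $X$ a smooth projective compactification of $\mathcal G/H$.
\begin{enumerate}
\item The set $X(k)$ has finitely many classes under rational equivalence. More generally, for every $d$ the cycles of degree zero supported on points of degree at most $d$ form a finite subgroup of $A_0(X)$.
\item If $X$ has regular models, then $A_0(X)$ is finite.
\end{enumerate}
\end{theo}

\begin{cor}\label{corgw}
For every finite \'etale group scheme $G$ over a number field $k$, solvable or not, the image of $H^1(k,G)$ in $\CH_0(X)$ is finite.
\end{cor}

The group structure enters only through fields of cohomological dimension one. Call a field {\em $p$-free} if its absolute Galois group is a free pro-$p$ group, possibly trivial. Consider the following condition on a smooth projective connected $k$-variety $X$.

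\smallskip
\noindent $(*)$ {\em There is a closed subset $C\subset X$ of dimension at most $1$ such that $\CH_0((X\setminus C)_F)\otimes\Z_{(p)}=0$ for every prime $p$ and every $p$-free field $F\supset k$.}
\smallskip

\begin{theo}\label{main}
Let $X$ be a smooth projective connected variety over a number field satisfying $(*)$.
\begin{enumerate}
\item For every $d$ the closed points of degree at most $d$ span a finitely generated subgroup of $\CH_0(X)$.
\item If $X$ has regular models, then $\CH_0(X)$ is finitely generated.
\end{enumerate}
\end{theo}

\begin{cor}\label{corfib}
Let $X=X_s\to\dots\to X_0$ be dominant morphisms of smooth projective connected varieties over a number field whose generic fibres are birational to homogeneous spaces of connected linear groups. Assume either that $X_0$ is a projective space and $X$ has a zero-cycle of degree $1$, or that $X_0$ is a curve and $X\to X_0$ has a section. Then the conclusions of Theorem \ref{main} hold for $X$.
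\end{cor}

For instance, the corollary covers conic and quadric bundles over $\P^n$ having a rational point. It therefore covers smooth cubic hypersurfaces of dimension at least $2$ that contain a line.

Two things are not proved here. We do not obtain the finiteness of $R$-equivalence itself, and we are unable to remove the assumption on regular models from the statements (2).

The idea of the proof is to reach a $p$-free field from $k(X)$ by a tower of Severi--Brauer fibrations and covers of degree prime to $p$. By $(*)$, cycles that lift to the top of the tower are supported on $C$ (Section \ref{seccd}). We show that a cycle which is sufficiently divisible at finitely many places lifts, up to an obstruction in a group of bounded order (Section \ref{secgen}). What remains is a local finiteness statement (Section \ref{secarith}).

\section{Preliminaries}

All fields have characteristic zero, except for residue fields of $p$-adic fields and of their models. Local fields may be archimedean. We freely use the birational invariance of $\CH_0$ for smooth projective varieties, and the fact that a zero-cycle on such a variety can be moved into any dense open subset.

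If $U$ is a smooth variety, call a zero-cycle {\em $U$-principal} if it is a sum of cycles $\iota_*\dv(g)$ of the following kind: $D$ is a smooth projective connected curve, $\iota:D^\circ\to U$ is a morphism from a dense open subset, and $g$ is a rational function on $D$ invertible along $D\setminus D^\circ$. We shall need four known results.

\begin{enumerate}
\item[(F1)] If $U$ is dense open in a smooth projective variety $X$, a zero-cycle on $U$ that is rationally trivial on $X$ is $U$-principal. This is the moving lemma for Bloch's cycle complex, applied to $X\setminus U$ (\cite{levine}, Part I, Chapter II, Section 3.5).
\item[(F2)] If $X$ is smooth and projective over a local field $F$, the map ${\rm Sym}^d(X)(F)\to\CH_0(X)/n$ is locally constant (\cite{wit12}, Lemme 1.8). By compactness, the points of degree at most $d$ span a finite subgroup of $\CH_0(X)/n$.
\item[(F3)] Over a number field, the complement of a closed subset of codimension at least $2$ in affine space satisfies strong approximation off any one place (\cite{hw16}, Lemma 1.8).
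\item[(F4)] Hilbert subsets of affine space over a number field satisfy weak approximation \cite{ekedahl}.
\end{enumerate}

The next lemma will allow us to approximate local rational equivalences by global ones. Let $W$ be smooth projective of dimension $d\geq1$, with a very ample line bundle $L$. If $b=(b_1,\dots,b_d)$ is a tuple of sections of positive powers of $L$ with finite zero scheme, write $Z(b)$ for the associated cycle. Its class in $\CH_0(W)$ depends only on the degrees of the $b_i$.

\begin{lemma}\label{ci}
Every rationally trivial zero-cycle on $W$ is a sum of differences $Z(b)-Z(b')$, where $b$ and $b'$ have the same degrees.
\end{lemma}

\begin{proof}
Let $g$ be a nonzero function on an integral curve $D\subset W$. Choose $b_1,\dots,b_{d-1}$ cutting out a curve $D'$ that contains $D$ with multiplicity one. Extend $g$ by $1$ on the other components of $D'_{\rm red}$. The resulting function is a quotient $b_d/b_d'$ of sections of a high power of $L$, neither vanishing on a component of $D'$. Then $\dv(g)=Z(b_1,\dots,b_{d-1},b_d)-Z(b_1,\dots,b_{d-1},b_d')$.
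\end{proof}

\begin{lemma}\label{disc}
Let $F$ be a local field and $n\geq1$. There is $\rho>0$ with the following property. Let $D$ be a smooth projective $F$-curve containing, as an analytic open subset, a disc $\{|t|<R\}$ over a finite extension $\kappa|F$. A divisor supported in $\{|t|<\rho R\}$ whose degree over $\kappa$ is divisible by $n$ has class in $n\Pic(D)$.
\end{lemma}

\begin{proof}
Let $x$ be a point of the small disc with minimal polynomial $Q\in\kappa[t]$ of degree $e$, and let $o$ be the centre. The line bundle $\calo(x-eo)$ is glued from trivial bundles by the function $Q(t)/t^e$ on the annulus $R/2<|t|<R$. For $\rho$ small the binomial series gives an $n$-th root of this function, defined over $\kappa$. By GAGA, $x-eo\in n\Pic(D)$.
\end{proof}

We shall also use Runge's theorem in the following form. Let $P\in F[t]$ be separable. Around the roots of $P$ there are arbitrarily small disjoint closed discs such that $F[t]$ is dense in the analytic functions on their union. In the nonarchimedean case one takes the components of $\{|P|\leq|c|\}$ for small $c\in F^\times$. By Lagrange interpolation the approximation can be made exact at finitely many given points.

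\section{Fields of cohomological dimension one}\label{seccd}

Fix a prime $p$. A {\em $p$-tower} is a sequence $Z=Z_s\to\dots\to Z_0=X$ of dominant morphisms of smooth projective connected varieties in which each step is of one of two types. Either it is generically finite of degree prime to $p$, or its generic fibre is the Severi--Brauer variety of an algebra of exponent $p$ and $p$-power degree. The construction in the next lemma is standard; compare Ducros \cite{ducros}.

\begin{lemma}\label{tower}
The function field $K$ of a smooth projective connected variety $X$ has a $p$-free extension $F$ such that every finite subset of $F$ lies in the function field of a $p$-tower over $X$.
\end{lemma}

\begin{proof}
Starting from $K$, alternate two operations. First pass to the fixed field of a $p$-Sylow subgroup of the absolute Galois group. Then pass to the free compositum of the function fields of the Severi--Brauer varieties of all division algebras of exponent $p$. The union $F$ has a pro-$p$ absolute Galois group, contains $\mu_p$ and satisfies $\Br(F)[p]=0$. Hence it is $p$-free. Any finite set of elements involves finitely many operations, each defined over a finitely generated subfield. We conclude by induction and resolution of singularities.
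\end{proof}

\begin{lemma}\label{liftrel}
Let $Z\to X$ be a $p$-tower over a $p$-free field $F$, and let $Z^\circ\subset Z$ be dense open. There exist a dense open $U\subset X$ and an integer $\delta$ prime to $p$ such that, for every $U$-principal cycle $z$, the cycle $\delta z$ is the image of a $Z^\circ$-principal cycle.
\end{lemma}

\begin{proof}
We may assume that the tower has one step. In the generically finite case choose $U$ over which the map is finite \'etale with preimage inside $Z^\circ$, and pull back.

In the other case choose $U$ over which $Z$ is a Severi--Brauer scheme and $Z^\circ$ meets all fibres. Let $z=\iota_*\dv(g)$ with $\iota:D^\circ\to U$, and let $A$ be the algebra induced over $K=F(D)$. As ${\rm cd}(K)\leq2$, the reduced norm of $A$ is surjective (\cite{suslin}, Theorem 24.8). Write $g=\Nrd(a)$.

Let $P\in D\setminus D^\circ$. The residue field of the completion $K_P$ has cohomological dimension at most $1$. So $A_{K_P}$ has index at most $p$ and contains an unramified maximal \'etale subalgebra, and the unit $g$ is the norm of a unit $a_P$ of this subalgebra. By Wang's theorem \cite{wang} on algebras of prime index, $a^{-1}a_P$ is a product of commutators. We approximate these commutators by global ones. We may thus assume that the reduced characteristic polynomial of $a$ is integral at all such $P$, and also that it is separable.

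Now $K[a]$ is a product of function fields of curves $D_j$. Each of them splits $A$, and the function $a$ on $D_j$ is invertible above $D\setminus D^\circ$. By weak approximation on projective space, $\iota$ lifts to maps $D_j\to Z$ sending the generic point and the zeros and poles of $a$ into $Z^\circ$. The sum of the divisors of $a$ on the $D_j$ is $Z^\circ$-principal and maps to $z$.
\end{proof}

\begin{lemma}\label{fibr}
Let $f:Y\to X$ be a dominant morphism of smooth projective connected varieties over a $p$-free field $F$. Assume that the generic fibre has a point over every $p$-free extension of $F(X)$, and that $A_0(Y_x)\otimes\Z_{(p)}=0$ for the closed points $x$ of a dense open $V\subset X$. Then $f_*$ is injective on $\CH_0(Y)\otimes\Z_{(p)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{tower} there are a $p$-tower $Z\to X$ and an $X$-morphism $s:Z\to Y$. Apply Lemma \ref{liftrel} to the preimage $Z^\circ$ of $V$; we may take $U\subset V$. Let $y$ be a cycle above $U$ with $f_*y$ rationally trivial. By (F1) there is a rationally trivial cycle $z'$ on $Z^\circ$ mapping to $\delta f_*y$. Then $\delta y-s_*z'$ is a sum of cycles of degree zero in fibres above $V$. Hence $y$ vanishes in $\CH_0(Y)\otimes\Z_{(p)}$.
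\end{proof}

Recall Springer's theorem: over a field of cohomological dimension at most $1$ every homogeneous space of a connected linear group has a rational point (\cite{serre}, III.2.4). The d\'evissage below resembles those of \cite{hw20} and \cite{ila}.

\begin{prop}\label{cdone}
Let $F$ be $p$-free and let $X$ be a smooth projective compactification of a homogeneous space of a connected linear $F$-group $\mathcal G$. Then $A_0(X)\otimes\Z_{(p)}=0$.
\end{prop}

\begin{proof}
By Springer's theorem the space is of the form $\mathcal G/H$. Note that finite extensions $F'|F$ are again $p$-free.

Assume first $H=1$. The reductive quotient of $\mathcal G$ is quasi-split, so $\mathcal G$ is stably birational to a torus. This torus is a quotient of a quasi-trivial torus by a subtorus, and the quotient map is surjective on $F'$-points for all $F'$. The claim follows, as quasi-trivial tori are rational.

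Next let $H$ be finite of order $p^e>1$, and use induction on $e$. The pro-$p$ Galois group fixes a nontrivial character $H\to\Z/p\cong\mu_p$. Through this character form $(\mathcal G\times\G_m)/H$, which is birational to $\mathcal G/H\times\G_m$. It maps to $\G_m/\mu_p\cong\G_m$, and the fibres are homogeneous spaces of $\mathcal G$ with stabilizers of order $p^{e-1}$. Lemma \ref{fibr} applies.

In general $H$ has a finite subgroup scheme meeting all its components (\cite{bs}, Lemme 5.11). The number of $p$-Sylow subgroups of the latter is prime to $p$, so one of them, say $P$, is defined over $F$. The fibre of $\mathcal G/P\to\mathcal G/H$ at an $F'$-point is a twisted form of $H/P$, and its number of geometric components is prime to $p$. One component is therefore defined over $F'$. It is homogeneous under a form of $H^0$, so it has an $F'$-point. Thus the map is surjective on zero-cycles, and the previous case concludes the proof.
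\end{proof}

\begin{cor}\label{examples}
The varieties in Theorem \ref{homog} and Corollary \ref{corfib} satisfy $(*)$.
\end{cor}

\begin{proof}
For $\mathcal G/H$ take for $C$ a rational point. In Corollary \ref{corfib} the map $\CH_0(X_F)\otimes\Z_{(p)}\to\CH_0(X_{0,F})\otimes\Z_{(p)}$ is injective, by Lemma \ref{fibr}, Proposition \ref{cdone} and Springer's theorem. Take for $C$ the support of a cycle of degree $1$, or the image of the section.
\end{proof}

\section{The general construction}\label{secgen}

In this section $k$ is a number field. For a smooth projective $k$-variety $W$, a finite set $S$ of places and $n\geq1$, put
$$
\CH_0(W)_{S,n}=\{z\in\CH_0(W)\mid z_{k_v}\in n\CH_0(W_{k_v})\ \text{for all }v\in S\}.
$$

Let $f:Y\to W$ be a Severi--Brauer step of a $p$-tower, given by an algebra of degree $m$. Choose a dense open $U\subset W$ over which $f$ is a Severi--Brauer scheme, with class $\alpha\in\Br(U)[p]$. Let $r$ be the number of irreducible components of $W\setminus U$.

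\begin{theo}\label{lift}
For every sufficiently large finite set $S$ and every power $n$ of $p$, the image of $\CH_0(W)_{S,nm}$ in $\CH_0(W)/f_*\CH_0(Y)_{S,n}$ has order at most $p^r$.
\end{theo}

Replacing $k$ by the field of constants of $W$, we may assume $W$ geometrically connected. The case $\dim W=0$ is clear, so let $d=\dim W\geq1$. We take $S$ to contain the archimedean places and those above $p$. We also require that $W$ has a smooth projective model $\mathcal W$ outside $S$, with a very ample line bundle $L$, and that $\alpha$ extends to a model $\mathcal U\subset\mathcal W$ of $U$ which is dense in each fibre. Put $N=nm$.

Let $D$ be a smooth projective geometrically connected curve with a morphism to $W$ whose image meets $U$, and let $D^\circ$ be the preimage of $U$. A divisor on $D^\circ$ or on $D^\circ_{k_v}$ is {\em split} if $\alpha$ vanishes at each of its points. A class in $\Pic(D)$ is {\em admissible} if it lies in $N\Pic(D_{k_v})$ for $v\in S$, and is the class of a split divisor modulo $N\Pic(D_{k_v})$ for $v\notin S$.

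The theorem follows from the next two propositions by the pigeonhole principle.

\begin{prop}\label{curve}
If $D\setminus D^\circ$ consists of at most $r$ closed points, the admissible classes have an image of order at most $p^r$ in $\CH_0(W)/f_*\CH_0(Y)_{S,n}$.
\end{prop}

\begin{prop}\label{move}
Finitely many elements of $\CH_0(W)_{S,N}$ are always images of admissible classes on a single curve $D$ for which $D\setminus D^\circ$ has at most $r$ closed points.
\end{prop}

The first proof is a variant of Salberger's method \cite{salberger}, as developed over curves in \cite{ct00}, \cite{frossard} and \cite{hw16}.

\begin{proof}[Proof of Proposition \ref{curve}]
Let $P_i$ ($i\in I$) be the points of $D$ where $\alpha$ ramifies. Let $\kappa_i$ be their residue fields and $L_i|\kappa_i$ the cyclic extensions of degree $p$ given by the residues. Consider the group of pairs $(z,(g_v))$ where $z$ is a divisor on $D^\circ$, the functions $g_v\in k_v(D)^\times$ are almost all equal to $1$, and
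$$
z+\dv(g_v)=A_v+NB_v
$$
with $A_v,B_v$ supported in $D^\circ_{k_v}$, $A_v$ split, and $A_v=0$ for $v\in S$. This group surjects onto the admissible classes. The Artin symbols in $L_i|\kappa_i$ of the id\`eles $(g_v(P_i))_v$ define a homomorphism from it to $(\Z/p)^I$. It suffices to show that for a pair in the kernel the image of $z$ lies in $f_*\CH_0(Y)_{S,n}$.

By class field theory we then have $(g_v(P_i))_v=c_iN_{L_i|\kappa_i}(\xi_i)$, with $c_i\in\kappa_i^\times$ and $\xi_i$ an id\`ele of $L_i$. Fix a closed point $H_0\in D^\circ$. Choose a finite set $S'\supset S$ outside which the following hold:
\begin{itemize}
\item $g_v=1$, the elements $c_i,\xi_i$ are units and the $L_i$ are unramified;
\item $D$ has a smooth projective model in which the closure of $D\setminus D^\circ$ is \'etale and disjoint from those of $z$ and $H_0$;
\item $\alpha$ extends to the complement of the closure of $D\setminus D^\circ$.
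\end{itemize}
By purity and the vanishing of the Brauer group of a finite field we have:

\smallskip
\noindent$(\dagger)$ {\em For $v\notin S'$, a closed point of $D^\circ_{k_v}$ is split unless it specializes to a point on the closure of some $P_i$ given by a prime of $\kappa_i$ inert in $L_i$.}
\smallskip

Fix $v_0\notin S'$ totally split in all the $L_i$. Let $H$ be a large multiple of $H_0$ and put $\mathcal L=\calo(z+NH)$.

{\em Local sections.} Let $v\in S'$. Changing $B_v$, we may assume $A_v$ effective. Multiplying $g_v$ by an $N$-th power, we obtain a section $s$ of $\mathcal L$ over $k_v$ with divisor $A_v+NB$, where $B$ is reduced, effective, supported in $D^\circ_{k_v}$ and disjoint from $A_v$. For $y\in B$ let $\tau_y$ be a local parameter at $y$. Let $\varpi_y$ be a uniformizer of the residue field $k_v(y)$, or $-1$ if $v$ is archimedean. By Riemann--Roch there is a section $s'$ such that $\tau_y^Ns'/s$ takes the value $-\varpi_y$ at each $y\in B$. Put $s_v=s+\varepsilon^Ns'$ with $\varepsilon\in k_v^\times$ small.

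The zeros of $s_v$ are close to those of $s$. By Krasner's lemma a zero $x$ near $y$ has residue field containing $k_v(y)$, and $\alpha(x)$ is the restriction of $\alpha(y)$. So the zeros near $A_v$ are split. At a zero near $y\in B$ we have
$$
(\tau_y/\varepsilon)^N=\varpi_y(1+o(1)),
$$
so $\varpi_y$ is an $N$-th power in $k_v(x)$. Put $\kappa'=k_v(y)(\varpi_y^{1/m})$ if $v$ is finite. If $v$ is archimedean, put $\kappa'={\bf C}$ for $p=2$ and $\kappa'=k_v(y)$ otherwise. In each case $\kappa'$ embeds in $k_v(x)$, splits $\alpha(y)$, and has degree dividing $m$ over $k_v(y)$. Hence the zero divisor of $s_v$ is split.

Choose a $\kappa'$-point $y'$ of $Y$ above $y$ and a local analytic section through it. The zeros near $y$ then lift to a cycle close to $N/[\kappa':k_v(y)]$ times the cycle defined by $y'$, and this coefficient is divisible by $n$. For $v\in S$ we have $A_v=0$. So by (F2) the lift of the zero divisor of $s_v$ lies in $n\CH_0(Y_{k_v})$. Its class does not depend on the lift, since the fibres at split points are projective spaces.

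All these properties hold for sections close enough to $s_v$. Moreover $s_v(P_i)/g_v(P_i)$ is a $p$-th power, so $s_v(P_i)/c_i$ is a norm from $L_i\otimes k_v$.

{\em Approximation.} Consider the $k$-variety of tuples $(g,(\lambda_i))$ with
$$
g\in H^0(D,\mathcal L),\qquad \lambda_i\in L_i,\qquad g(P_i)=c_iN_{L_i|\kappa_i}(\lambda_i).
$$
As $H$ is large, evaluation at the $P_i$ is surjective, even over the ring of $S'$-integers. So this variety is an affine space. View $\lambda_i$ as a point of $\A^p_{\kappa_i}$, and require it to lie in $R_{\kappa_i|k}(\A^p\setminus\{0\})$. This removes a closed subset of codimension $p\geq2$. The remaining open set has $k_v$-points with $g=s_v$ for $v\in S'$, and integral points with $\lambda_i=\xi_{i,v}$ for $v\notin S'$. By (F3) it has a rational point close to the former and integral outside $S'\cup\{v_0\}$.

Outside $S'\cup\{v_0\}$ the element $g(P_i)$ is a unit at all primes inert in $L_i$. By $(\dagger)$ and the local step, the zero divisor $\Delta=z+NH+\dv(g)$ lies in $D^\circ$ and is split at every place. By the Albert--Brauer--Hasse--Noether theorem it is split. A lift of it to $Y$ belongs to $\CH_0(Y)_{S,n}$. Finally $mH$ lifts to $Y$, so $NH$ lifts to an element of $n\CH_0(Y)$.
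\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Represent the given classes by cycles $z_1,\dots,z_h$ on $U$.

{\em Step 1: changing the representatives.} For $v\in S$, Lemma \ref{ci} expresses $z_i$ over $k_v$ as $N$ times a cycle plus a sum of differences $Z(b)-Z(b')$. For each such pair choose a pair $(\tilde b,\tilde b')$ over $k$ of the same degrees, with zeros in $U$. We take it close to $(b,b')$ at $v$, and at each other place of $S$ close to a fixed pair with equal entries. Subtract $Z(\tilde b)-Z(\tilde b')$ from $z_i$. This does not change the class of $z_i$.

Let $x:\Spec E\to U$ be the reduced union of the new supports; we may assume it is nonempty. The degree of the \'etale algebra $E$ is bounded independently of the quality of the approximation. For each $v\in S$ there is a finite Galois stable set $\mathcal Y_v\subset W(\bar k_v)$, also independent of it, with the following property. Every geometric point of $\Spec E$ is as close as we wish to a point of $\mathcal Y_v$, and the total multiplicity of each $z_i$ near each point of $\mathcal Y_v$ is divisible by $N$. The required closeness will be fixed in Step 3.

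{\em Step 2: a family of curves.} Let $\mathbf B$ be the affine space $H^0(W,L)^d$ and let $\Gamma=\{(w,b)\in W\times\mathbf B\mid b(w)=0\}$. This is a vector bundle over $W$, of the same dimension as $\mathbf B$. The map $\Gamma\to\mathbf B$ is \'etale at $(w,b)$ when the entries of $b$ meet transversally at $w$. The same definitions make sense over $\mathcal W$.

For a generator $\theta$ of the $k$-algebra $E$ and an integer $M>\dim_kE$ consider the vector space
$$
\Phi_M=\{\varphi\in\mathbf B\otimes k[t]\mid\deg\varphi\leq M,\ \varphi(\theta)(x)=0\}.
$$
Let $D_\varphi\subset W\times\P^1$ be the zero scheme of $\varphi$. It contains the image of $(x,\theta)$, whose ideal sheaf twisted by $L\boxtimes\calo(M)$ is globally generated. Thus for general $\varphi$ it is a smooth geometrically connected curve.

If $W'$ is a component of $W\setminus U$, the incidence variety of $\Phi_M$ and $W'\times\P^1$ is a vector bundle over $W'\times\P^1$, hence irreducible. So for $\varphi$ in a Hilbert subset, $D_\varphi$ has at most $r$ closed points outside $D_\varphi^\circ$.

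View the $z_i$ as divisors on $D_\varphi$. They are split at the places outside a finite set $S'\supset S$, which depends only on $x$. For each $v\in S'$ we shall find a nonempty open set of generators $\theta$ of $E\otimes k_v$ with the following property: for large $M$, the condition of admissibility at $v$ holds for all smooth $D_\varphi$ with $\varphi$ in a nonempty open subset of $\Phi_M\otimes k_v$. Choosing $\theta$ by weak approximation and then $\varphi$ by (F4) will finish the proof.

{\em Step 3: the places of $S$.} Let $y$ run over the closed points defined by $\mathcal Y_v$, with residue fields $\kappa_y$. Choose $b_y\in\mathbf B(\kappa_y)$ such that $\Gamma\to\mathbf B$ is \'etale at $(y,b_y)$. This map has an analytic section over a polydisc $\mathcal N_y$ around $b_y$. Choose distinct closed points $a_y\in\A^1_{k_v}$ with residue fields $\kappa_y$, and discs $\Delta_y$ around them to which Runge's theorem applies.

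By Krasner's lemma $E\otimes k_v=\prod E_y$, where $E_y$ is the \'etale $\kappa_y$-algebra of the points near $y$. Since its degree is bounded, there are finitely many possibilities for $E_y$. For each of them fix a compact set, with nonempty interior, of generators $\theta$ lying in the disc around $a_y$ that is $\rho$ times as large as $\Delta_y$. Here $\rho$ is given by Lemma \ref{disc} for the integer $N$.

Lift $x$ to a point $(x,b)\in\Gamma(E_y)$ close to $(y,b_y)$. Let $\varphi_y\in\mathbf B\otimes\kappa_y[t]$ be the polynomial of degree less than $[E_y:\kappa_y]$ with $\varphi_y(\theta)=b$. If the approximation in Step 1 is good enough, then $\varphi_y$ is so close to the constant $b_y$ that it maps $\Delta_y$ well inside $\mathcal N_y$. This holds uniformly for the choices of $E_y$ and $\theta$ made above, and we now fix the approximation accordingly.

By Runge's theorem there is $\varphi\in\Phi_M\otimes k_v$, for large $M$, close to $\varphi_y$ on each $\Delta_y$. For this $\varphi$ and all nearby ones, the section over $\mathcal N_y$ embeds $\Delta_y$ in $D_\varphi$, and its image contains $\Spec E_y$. The part of $z_i$ in this disc has degree over $\kappa_y$ divisible by $N$. By Lemma \ref{disc} we get $z_i\in N\Pic(D_{\varphi,k_v})$.

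{\em Step 4: the places of $S'\setminus S$.} Write $E\otimes k_v=\prod E_j$ as a product of fields, and let $x_j\in\mathcal W(\calo_{E_j})$ be the corresponding points. Choose discs $\{|t-a_j|\leq|c_j|\}$, with $a_j,c_j\in k_v$, to which Runge's theorem applies. Take $\theta=(a_j+c_j\vartheta_j)_j$, where $\calo_{E_j}=\calo_v[\vartheta_j]$; this is an open condition on $\theta$.

Lift $x_j$ to a point $(x_j,b_j)\in\Gamma(\calo_{E_j})$ in the \'etale locus of $\Gamma\to\mathbf B$, and write $b_j=\psi_j(\vartheta_j)$ with $\psi_j$ a polynomial over $\calo_v$. On the special fibre, the part of $\Gamma$ above $\mathcal W\setminus\mathcal U$ maps into a hypersurface of $\mathbf B$. Adding to $\psi_j$ a multiple of the minimal polynomial of $\vartheta_j$, we may assume that the reduction of $\psi_j$ does not map into this hypersurface. By Runge's theorem, the $\varphi\in\Phi_M\otimes k_v$ such that
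$$
\varphi(a_j+c_js)\equiv\psi_j(s)\pmod{\mathfrak m_v}\qquad\text{for all }j
$$
form a nonempty open set when $M$ is large.

For such a $\varphi$ let $\mathcal D_j$ be the closure of $D_\varphi$ in $\mathcal W\times\P^1_{\calo_v}$, formed using the coordinate $s$. It is smooth over $\calo_v$ at the specialization of $x_j$, and the component of the special fibre through that point meets the preimage of $\mathcal U$. So the closure of $x_j$ is a Cartier divisor. On the special fibre it is linearly equivalent to a divisor supported on smooth points of that component lying above $\mathcal U$. These points lift to integral points above $\mathcal U$, which are split. Since $v\nmid p$, the Kummer sequence and proper base change show that $\Pic(\mathcal D_j)/N$ injects into the corresponding group of the special fibre. Hence $x_j$ is equivalent to a split divisor modulo $N$.
\end{proof}

\section{Arithmetic base fields}\label{secarith}

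We begin with the local input. For $n$ prime to the residue characteristic the following finiteness is due to Saito and Sato \cite{ss}; see also \cite{ct05} for compactifications of groups. We need it for all $n$. The idea of lowering the degree of a point by means of an interpolating curve and Weil's bounds is borrowed from Deligne's finiteness theorem for $\ell$-adic sheaves \cite{ek}.

\begin{prop}\label{local}
Let $F$ be a $p$-adic field with ring of integers $\calo$, and let $\mathcal W$ be a connected regular projective flat $\calo$-scheme with generic fibre $W$. Then $\CH_0(W)/n$ is finite for every $n\geq1$.
\end{prop}

\begin{proof}
Let $\F$ be the residue field, $\varpi$ a uniformizer and $W_0$ the special fibre. We may assume $d=\dim W\geq1$. By (F2) it is enough to show that a closed point $x$ of large degree $m$ is equivalent modulo $n$ to a combination of points of degree $O(\log m)$. All implied constants depend only on $\mathcal W$.

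{\em A curve through $x$.} Choose sections $\sigma_0,\dots,\sigma_d$ without common zero of a very ample line bundle on $\mathcal W$, and a basis of its global sections. For basis elements $\tau_1,\dots,\tau_d$, the sections $\sigma_0^p$ and $\sigma_i^p+\sigma_0^{p-1}\tau_i$ define a finite flat morphism $\pi:\mathcal W\to\P^d_\calo$. On $W_0$ its affine coordinates $u_i$ satisfy $du_i=d(\tau_i/\sigma_0)$. Permuting the $\sigma_i$ and varying the $\tau_i$ gives finitely many morphisms. For one of them the $u_i$ are regular at the specialization $\bar x$ of $x$, and the $du_i$ are linearly independent in the fibre of $\Omega^1_{W_0}$ at $\bar x$.

Write the ring of integers of $F(x)$ as $\calo[\theta]$. Write $u_i(x)=\varphi_i(\theta)$ with $\varphi_i\in\calo[t]$ of degree at most $m$ and $\varphi_1$ monic of degree $m$. This defines a morphism $\P^1_\calo\to\P^d_\calo$. The fibre product $\mathcal D=\mathcal W\times_{\P^d}\P^1$ is finite flat of bounded degree $\delta$ over $\P^1_\calo$. It is regular at $(\bar x,\bar\theta)$, because its equations $u_i-\varphi_i(t)$ have independent differentials there. Hence $\Spec\calo[\theta]$ is a Cartier divisor on $\mathcal D$, and $x$ lies in the image of the first Chern class map $\Pic(\mathcal D)\to\CH_0(W)$.

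It remains to prove that $\Pic(\mathcal D)/n$ is generated by effective Cartier divisors that are finite flat over $\calo$ of degree $O(\log m)$. Call these divisors {\em small}. The special fibre $D_0$ is Cohen--Macaulay and $\calo$ is henselian. So a germ of a function at a closed point of $D_0$, whose reduction has colength $O(\log m)$ over $\F$, cuts out a small divisor.

The direct image $\mathcal E$ of $\calo_{D_0}$ on $\P^1_\F$ is the pullback of one of finitely many vector bundles by a map of degree $m$. Its slopes are therefore $O(m)$ in absolute value.

{\em The reduced fibre.} The curve $D_{0,\rm red}$ has $h^1(\calo)=O(m)$. So the genera of its normalized components and the degree of its conductor are $O(m)$. By Weil's bounds for ray class characters, a character of $\Pic(D_{0,\rm red})$ that is trivial on the smooth points of degree $O(\log m)$ is trivial, for a suitable implied constant. These points thus generate $\Pic(D_{0,\rm red})$. Their local parameters lift to equations of small divisors, since the multiplicities of $D_0$ are at most $\delta$.

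{\em Nilpotents.} Let $\mathcal I_j\subset\mathcal E$ be the ideal of sections lying generically in the $j$-th power of the nilradical, so that $\mathcal I_\delta=0$. The quotient $\mathcal E/\mathcal I_1$ is a reduced algebra and has no positive slope. It follows that the slopes of $\mathcal I_1$ are at least $-O(m)$. The same holds for $\mathcal I_j$, which is the saturation of the image of $\mathcal I_1^{\otimes j}$.

Choose distinct irreducible polynomials $P_i\in\F[t]$ of degree $O(\log m)$ whose degrees add up to a sufficiently large multiple of $m$. Then $H^1(\mathcal I_j)$ and $H^1(\mathcal E)$ are generated by principal parts $\eta/P_i$, where $\eta$ is a local section at a point of $D_0$ above $P_i$.

The kernel of $\Pic(\mathcal E/\mathcal I_{j+1})\to\Pic(\mathcal E/\mathcal I_j)$ is a quotient of $H^1(\mathcal I_j)$. The class of $\eta/P_i$ in it is the difference of the small divisors defined by lifts of $P_i+\eta$ and $P_i$. Likewise the kernel of $\Pic(\mathcal D/\varpi^{j+1})\to\Pic(\mathcal D/\varpi^j)$ is a quotient of $H^1(\mathcal E)$, and here we use $P_i+\varpi^j\eta$. Thus the small divisors generate $\Pic(\mathcal D/\varpi^j)$ for every $j$.

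For large $j$, the binomial series and Grothendieck's existence theorem show that the kernel of $\Pic(\mathcal D)\to\Pic(\mathcal D/\varpi^j)$ lies in $n\Pic(\mathcal D)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $Q=\CH_0(X\setminus C)$, the cokernel of $\CH_0(C)\to\CH_0(X)$. The group $\CH_0(C)$ is finitely generated by the Mordell--Weil theorem. So it suffices to show that the subgroup $M\subset\CH_0(X)$ under consideration has finite image in $Q$.

We use the following standard remark. Let $q:Z\to X$ be a dominant morphism of smooth projective connected varieties. If $e$ times the generic point of $X$ is rationally equivalent over $k(Z)$ to a cycle on $C$, then $e$ kills the image of $\CH_0(Z)$ in $Q$. Indeed, the equivalence spreads out over a dense open subset of $Z$, into which any zero-cycle can be moved.

Applying $(*)$ to an algebraic closure of $k(X)$ and taking norms, we may use the remark with $Z=X$. Hence $Q$ has finite exponent, and we may work with $Q\otimes\Z_{(p)}$ for a single prime $p$.

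Apply $(*)$ to the field $F$ of Lemma \ref{tower}. We obtain a $p$-tower $Z\to X$ such that $\CH_0(Z)$ maps to zero in $Q\otimes\Z_{(p)}$. Choose $S$ large enough for all its Severi--Brauer steps, and let $n$ be the product of the degrees of the algebras involved. At a generically finite step $\pi:W'\to W$, the pullback $\pi^*$ preserves local divisibility and $\pi_*\pi^*$ is multiplication by an integer prime to $p$. Combining this with Theorem \ref{lift}, we see that a subgroup of finite index of $\CH_0(X)_{S,n}\otimes\Z_{(p)}$ comes from $Z$. Thus $\CH_0(X)_{S,n}$ has finite image in $Q\otimes\Z_{(p)}$.

It remains to see that $M$ has finite image in $\prod_{v\in S}\CH_0(X_{k_v})/n$. In case (1) this is (F2). In case (2) it follows from Proposition \ref{local} at the finite places and from (F2) at the archimedean ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog} and of Corollaries \ref{corgw} and \ref{corfib}]
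Corollary \ref{corfib} follows from Theorem \ref{main} and Corollary \ref{examples}. For $\mathcal G/H$ the set $C$ is a rational point, so $A_0(X)\cong Q$ is a torsion group. Its finitely generated subgroups are finite, which gives Theorem \ref{homog}. Corollary \ref{corgw} is the case $\mathcal G={\rm SL}_N$, $H=G$.
\end{proof}

\begin{rema}\rm
Regular models were used only to know that the groups $\CH_0(X_{k_v})/n$ are finite for $v\in S$. In particular nothing is required of the models of the auxiliary varieties in the tower.
\end{rema}

\begin{thebibliography}{99}

\bibitem{bloch} S. Bloch, On the Chow groups of certain rational surfaces, {\em Ann. Sci. \'Ec. Norm. Sup.} {\bf 14} (1981), 41--59.

\bibitem{bs} A. Borel, J.-P. Serre, Th\'eor\`emes de finitude en cohomologie galoisienne, {\em Comment. Math. Helv.} {\bf 39} (1964), 111--164.

\bibitem{ct83} J.-L. Colliot-Th\'el\`ene, Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces, {\em Invent. Math.} {\bf 71} (1983), 1--20.

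\bibitem{ct00} J.-L. Colliot-Th\'el\`ene, Principe local-global pour les z\'ero-cycles sur les surfaces r\'egl\'ees, {\em J. Amer. Math. Soc.} {\bf 13} (2000), 101--127.

\bibitem{ct05} J.-L. Colliot-Th\'el\`ene, Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique, {\em Invent. Math.} {\bf 159} (2005), 589--606.

\bibitem{ctsja} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, Principal homogeneous spaces under flasque tori: applications, {\em J. Algebra} {\bf 106} (1987), 148--205.

\bibitem{demeio} J. L. Demeio, Solvable descent and the Grunwald problem for solvable groups, arXiv:2604.18099.

\bibitem{ducros} A. Ducros, Dimension cohomologique et points rationnels sur les courbes, {\em J. Algebra} {\bf 203} (1998), 349--354.

\bibitem{ekedahl} T. Ekedahl, An effective version of Hilbert's irreducibility theorem, in {\em S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Birkh\"auser, 1990, 241--249.

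\bibitem{ek} H. Esnault, M. Kerz, A finiteness theorem for Galois representations of function fields over finite fields (after Deligne), {\em Acta Math. Vietnam.} {\bf 37} (2012), 531--562.

\bibitem{frossard} E. Frossard, Obstruction de Brauer--Manin pour les z\'ero-cycles sur des fibrations en vari\'et\'es de Severi--Brauer, {\em J. reine angew. Math.} {\bf 557} (2003), 81--101.

\bibitem{hs} D. Harari, T. Szamuely, On the defect in the generalized Grunwald--Wang problem, arXiv:2603.04201.

\bibitem{hw16} Y. Harpaz, O. Wittenberg, On the fibration method for zero-cycles and rational points, {\em Ann. of Math.} {\bf 183} (2016), 229--295.

\bibitem{hw20} Y. Harpaz, O. Wittenberg, Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse, {\em J. Amer. Math. Soc.} {\bf 33} (2020), 775--805.

\bibitem{ila} D. Izquierdo, G. Lucchini Arteche, Homogeneous spaces, algebraic $K$-theory and cohomological dimension of fields, {\em J. Eur. Math. Soc.} {\bf 24} (2022), 2169--2189.

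\bibitem{levine} M. Levine, {\em Mixed motives}, Math. Surveys Monogr. {\bf 57}, Amer. Math. Soc., 1998.

\bibitem{ps} R. Parimala, V. Suresh, Zero-cycles on quadric fibrations: finiteness theorems and the cycle map, {\em Invent. Math.} {\bf 122} (1995), 83--117.

\bibitem{ss} S. Saito, K. Sato, A finiteness theorem for zero-cycles over $p$-adic fields, {\em Ann. of Math.} {\bf 172} (2010), 1593--1639.

\bibitem{salberger} P. Salberger, Zero-cycles on rational surfaces over number fields, {\em Invent. Math.} {\bf 91} (1988), 505--524.

\bibitem{serre} J.-P. Serre, {\em Cohomologie galoisienne}, 5th ed., Springer-Verlag, 1994.

\bibitem{suslin} A. A. Suslin, Algebraic $K$-theory and the norm-residue homomorphism, {\em J. Soviet Math.} {\bf 30} (1985), 2556--2611.

\bibitem{wang} S. Wang, On the commutator group of a simple algebra, {\em Amer. J. Math.} {\bf 72} (1950), 323--334.

\bibitem{wit12} O. Wittenberg, Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque, {\em Duke Math. J.} {\bf 161} (2012), 2113--2166.

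\bibitem{witsurvey} O. Wittenberg, Rational points and zero-cycles on rationally connected varieties over number fields, arXiv:1604.08543.

\end{thebibliography}
\end{document}
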